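\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Direct orbits in Hill's lunar problem]{Global continuation and symmetry breaking of the direct orbits in Hill's lunar problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hill's family of doubly symmetric direct periodic orbits continues to every energy without collisions, and that on the way it passes through a cusped orbit and develops loops. We also prove that the family loses stability below the critical energy, and that two families with only one symmetry bifurcate there. This is the symmetry breaking found numerically by H\'enon in 1969. The proofs do not use a computer.
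\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Periodic orbits of an autonomous Hamiltonian system come in families, and one wants to know how far a family extends and where other families branch from it. Perturbation theory answers these questions near an integrable limit. Away from such a limit the answers are mostly numerical, even for the family on which lunar theory is built.

Hill's lunar problem \cite{Hill} describes a satellite of a planet in the tidal field of a distant sun. In a rotating frame its Hamiltonian is
\[
F(q,p)=\frac12|p|^2-\frac1{|q|}+q_2p_1-q_1p_2-q_1^2+\frac12q_2^2,
\]
see \cite[Section 5.8]{FvK}. It is invariant under the antisymplectic involutions
\[
\rho_1(q,p)=(q_1,-q_2,-p_1,p_2),\qquad \rho_2(q,p)=(-q_1,q_2,p_1,-p_2).
\]
Hill constructed a family of direct ovals that have both symmetries and are almost circular at very negative energies. One of them is the first approximation to the orbit of the Moon. Following the family numerically, he reached an orbit with two cusps, his ``Moon of maximum lunation''. Poincar\'e \cite[\S41]{Poincare} argued that beyond this orbit the cusps should turn into loops. H\'enon \cite{Henon} named the family $g$ and followed it numerically to large positive energies. He found that it becomes unstable slightly below the critical energy. At that point two families $g'$ branch off, which keep the symmetry $\rho_1$ and are exchanged by $\rho_2$.

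Convergence of Hill's series gives an initial segment of $g$. This goes back to Lyapunov \cite{Lyapunov}; see \cite{Schmidt,SM} for later work. Birkhoff \cite{Birkhoff} found retrograde orbits below the critical energy by shooting, and Liu and Salom\~ao \cite{LS} recently proved Birkhoff's conjecture on global surfaces of section for Hill's problem. Global bifurcation from the equilibria is studied in \cite{MR}. For $g$ and $g'$, indices and bifurcation networks have been computed numerically \cite{Aydin,AB}. Computer-assisted proofs of symmetry breaking are available for halo orbits \cite{WW}.

H\'enon's observation is the motivating example of Kim, Kim and Kwon \cite{KKK}. They use local Floer homology to show that a change of index along a family of symmetric orbits forces a bifurcation. In Hill's problem the change of index is taken from a numerical experiment, and global questions are left open.

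The aim of this paper is to prove both the global continuation of $g$ and its symmetry breaking. To our knowledge neither was known. The obstacle to continuation is compactness. Above the critical value the energy levels are unbounded, and a branch might also end in a collision or at an equilibrium. We show that the property of crossing the $q_1$-axis only twice cannot be lost along the branch, and that it excludes all of these endings. The obstacle to symmetry breaking is that it occurs far from the Kepler limit. We show that in Levi-Civita coordinates two Fourier modes describe the orbit well enough to verify the change of index by hand. Once these two points are settled, degree theory and a finite dimensional reduction finish the proofs.

\section{Statement of the results}

\subsection{Setup}
Write $z=q_1+iq_2=x+iy=re^{i\theta}$. The equations of motion and the Jacobi constant $\Gamma=-2F$ are
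\begin{equation}\label{eq:hill}
\ddot x-2\dot y=3x-\frac{x}{r^3},\qquad \ddot y+2\dot x=-\frac{y}{r^3},\qquad
\Gamma=3x^2+\frac2r-\dot x^2-\dot y^2 .
\end{equation}
Our frame rotates as in \cite{Henon}; the convention of \cite{KKK} differs by a reflection. The equilibria are $z=\pm3^{-1/3}$. Energies below the critical value correspond to $\Gamma>3^{4/3}=4.3267\ldots$. The involutions $\rho_1$ and $\rho_2$ send a solution $z(t)$ to $\bar z(-t)$ and $-\bar z(-t)$.

\begin{definition}\label{def:arc}
A \emph{quarter arc} is a collision-free solution $z\colon[0,T]\to\mathbb C\setminus\{0\}$ of \eqref{eq:hill} with
\[
x(0)>0,\qquad y(0)=\dot x(0)=0,\qquad y>0\ \text{on }(0,T],\qquad x(T)=\dot y(T)=0 .
\]
It is an \emph{oval} if $\dot r>0$ and $\dot\theta>0$ on $(0,T)$. It is \emph{cusped} if $\dot x(T)=0$, and \emph{looped} if $\dot x(T)>0$.
\end{definition}

By reflection, a quarter arc extends to a doubly symmetric orbit of period $4T$. This orbit meets the $x$-axis exactly twice and winds once around the origin in the direct sense. We identify the arc with the orbit. A cusped orbit comes to rest on the $y$-axis. A looped arc crosses the $y$-axis before time $T$, so that the orbit has a double point there. We denote by $\G$ the set of quarter arcs, topologized by their initial conditions.

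\subsection{Continuation and bifurcation}
Our first result describes the family as a whole.

\begin{theorem}\label{thm:global}
The function $\Gamma\colon\G\to\R$ is proper, and there is $\Gamma_1>0$ such that each $\Gamma\ge\Gamma_1$ is attained by exactly one quarter arc. These arcs are ovals and lie in one connected component $g$ of $\G$. Moreover:
\begin{enumerate}
\item The set $g$ is path connected and $\Gamma(g)=\R$. In particular, Hill's lunar problem has a collision-free doubly symmetric direct periodic orbit at every energy.
\item Let $\gamma\colon[0,1]\to g$ be a path that starts in $\{\Gamma\ge\Gamma_1\}$ and ends in $\{\Gamma\le0\}$. Then there is $s_1\in(0,1)$ such that $\gamma(s)$ is an oval for $s\le s_1$, the orbit $\gamma(s_1)$ is cusped, and $\gamma(s)$ is looped for some $s>s_1$ arbitrarily close to $s_1$.
\end{enumerate}
\end{theorem}

Our second result is H\'enon's symmetry breaking. We call a periodic orbit \emph{linearly stable} if its linearized return map in the energy level is conjugate to a rotation.

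\begin{theorem}\label{thm:break}
There is a real analytic family $\{g_\eps\}_{\eps\in(0,0.42]}$ in $g$ with $\Gamma(g_\eps)\to\infty$ as $\eps\to0$ and $\Gamma(g_\eps)>4.36$ for all $\eps$. There is also $\eps_*\in(0.36,0.42)$ with
\[
3^{4/3}<4.36<\Gamma(g_{\eps_*})<4.65
\]
such that the following hold.
\begin{enumerate}
\item The orbit $g_\eps$ is linearly stable for $\eps\le0.36$, which includes all members with $\Gamma\ge4.65$, and for $\eps<\eps_*$ close to $\eps_*$. It is hyperbolic for $\eps>\eps_*$ close to $\eps_*$ and for $\eps=0.42$.
\item There is a continuous family $\{g'_p\}_{|p|<p_0}$ of simple $\rho_1$-symmetric periodic orbits with $g'_0=g_{\eps_*}$ and $\rho_2(g'_p)=g'_{-p}$. For $p\ne0$ the orbit $g'_p$ is not $\rho_2$-symmetric.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For every sufficiently small mass ratio, the planar circular restricted three-body problem has a hyperbolic symmetric periodic orbit with energy below the first critical value whose trace is a simple closed curve, traversed in the direct sense around the light primary.
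\end{corollary}

\begin{remark}
Some finer features of H\'enon's diagram are not proved here. We do not show that the quarter arc is unique at every energy, or that $\eps_*$ is the only bifurcation value in $(0.36,0.42)$. Nor do we determine the direction in which $g'$ opens, or its global continuation.
\end{remark}

\subsection{Outline of the proofs of the theorems}
The function $\dot y+2x$ decreases in the upper half plane, and the angular momentum decreases in the first quadrant. The first of these facts is already used in Birkhoff's shooting argument \cite{Birkhoff,FvK}. Together they show that a limit of quarter arcs cannot touch the $x$-axis at a point with $2x^3<1$. If it touches at a point with $2x^3\ge1$, then its past drifts away and cannot start perpendicularly on the axis. This leads to properness, and a degree argument gives $\Gamma(g)=\R$. A maximum principle for $\dot r$ shows that the branch can leave the set of ovals only through a cusp.

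For Theorem \ref{thm:break} we follow Hill and Lyapunov in solving for Fourier coefficients, but we do so for the regularized equation, which is polynomial. A contraction around a two-term approximation gives $g_\eps$. We then show that the second variation, restricted to the variations that break $\rho_2$, has Morse index one for $\eps\le0.36$ and zero for $\eps=0.42$.

\subsection{Example: the Moon}
Up to a small correction, $\eps$ is twice Hill's parameter $m$, the ratio of the synodic month to the year. The Moon has $\eps\approx0.16$ and $\Gamma\approx6.5$, which lies in the stable range of Theorem \ref{thm:break}. H\'enon's numerical bifurcation value $\Gamma\approx4.49999$ corresponds to $\eps\approx0.39$.

\section{Direct orbits and their second variation}

\subsection{Monotone quantities}
Set
\[
w=\dot y+2x,\qquad D=y-2\dot x,\qquad M=r^2\dot\theta+r^2 .
\]
From \eqref{eq:hill} we obtain
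\begin{gather}
\dot w=-\frac y{r^3},\qquad \dot D=-3w+\frac{2x}{r^3},\qquad \dot M=-3xy,\label{eq:mono}\\
\ddot x+x=2w-\frac x{r^3},\qquad \dot x^2+(x-2w)^2=3w^2+\frac2r-\Gamma.\label{eq:osc}
\end{gather}
A \emph{weak quarter arc} is defined as in Definition \ref{def:arc}, with $y>0$ replaced by $y\ge0$. Along such an arc $w$ is non-increasing and $w(T)=0$, so $w\ge0$.

\begin{lemma}\label{lem:inner}
Consider a collision-free solution with $y\ge0$ and $w\ge0$ that starts at $z=x_1>0$ with $\dot y=0$ and later reaches the $y$-axis. Then $2x_1^3\ge1$. The same holds if the solution tends to the equilibrium $x_1>0$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
Initially $w=2x_1$ and $M=x_1^2$. Until the first zero of $x$ we have $\dot M\le0$, and hence $r^2\dot\theta\le x_1^2$. Therefore
\[
-\dot w=\frac{\sin\theta}{r^2}\ge\frac{\dot\theta\sin\theta}{x_1^2}.
\]
During this time $\theta$ goes from $0$ to $\pi/2$. Integration gives $2x_1\ge x_1^{-2}$.
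\end{proof}

\begin{lemma}\label{lem:tangent}
Every weak quarter arc is a quarter arc and has $\dot y(0)>0$.
\end{lemma}

\begin{proof}
Otherwise $y(t_1)=\dot y(t_1)=0$ for some $t_1\in[0,T)$. Then $x_1:=x(t_1)=w(t_1)/2$ is positive, and $x_1^{-2}\le2x_1$ by Lemma \ref{lem:inner}. If $t_1=0$, then $\ddot y(0)=0$ and $\dddot y(0)=-2(3x_1-x_1^{-2})<0$, which contradicts $y\ge0$. Hence $t_1>0$, and $\ddot y(t_1)\ge0$ gives $V:=-\dot x(t_1)\ge0$.

We use the backward time $s=t_1-t\in[0,t_1]$. On this interval $w\ge2x_1$. Wherever $r\ge x_1$ we have $|x|/r^3\le2x_1$, so that $u=x-x_1$ and $D$ satisfy
\[
\frac{d^2u}{ds^2}+u\ge x_1,\qquad \frac{dD}{ds}\ge2x_1 .
\]
At $s=0$ we have $u=0$, $du/ds=V$ and $D=2V$. In particular $r>x_1$ for small $s>0$. As long as $r\ge x_1$ we get
\[
D\ge2V+2x_1s,\qquad\text{and}\qquad u\ge x_1(1-\cos s)\quad\text{if }s\le\pi .
\]
Since $D=0$ at $s=t_1$, there is a first $s_1>0$ with $r=x_1$. The bound on $u$ shows that $s_1>\pi$. At $s_1$ the Jacobi integral gives $\dot x^2\le3x_1^2+2/x_1-\Gamma=V^2$. Consequently $y=D+2\dot x\ge2\pi x_1>r$ at $s_1$, which is impossible.
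\end{proof}

\begin{lemma}\label{lem:bounded}
Every quarter arc has $x(0)<2$. The quarter arcs with $\Gamma$ in a bounded interval lie in a bounded subset of the plane.
\end{lemma}

\begin{proof}
Suppose that $x_0:=x(0)\ge2$, and note that $w_0:=w(0)\ge2x_0$. As long as $x\ge x_0$ and $t\le\pi$, both $|\dot w|$ and $x/r^3$ are at most $1/4$. By \eqref{eq:osc}, the function $u=x-x_0$ then satisfies
\[
\ddot u+u\ge\kappa:=2w_0-x_0-2>0,
\]
so $u\ge\kappa(1-\cos t)$. This inequality therefore persists up to $t=\pi$, and $T>\pi$. But then
\[
y(\pi)=\int_0^\pi(w-2x)\,dt\le\pi(w_0-2x_0-2\kappa)=\pi(4-3w_0)<0,
\]
a contradiction.

Now let $\Gamma$ be bounded, and let $c$ denote constants that depend only on this bound. If the arc reaches $r=2$, its speed there is bounded, and so $0\le w\le c$ from the first such time on. By \eqref{eq:osc} we have $|x|,|\dot x|\le c$ wherever $r\ge2$.

It remains to bound $Y=\max y=y(t_2)$. Suppose $Y$ is large, and let $t_1<t_2$ be the last time before $t_2$ with $y=Y/2$. On $[t_1,t_2]$ we have $Y/2\le y\le r\le2Y$. Hence $-\dot w\ge1/(16Y^2)$ and $w(t)\ge(t_2-t)/(16Y^2)$. Integrating the equation for $D$, we find
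\[
\frac Y2-c\le D(t_2)-D(t_1)\le-\frac{3(t_2-t_1)^2}{32Y^2}+\frac{c\,(t_2-t_1)}{Y^3}\le\frac{3c^2}{Y^4}.
\]
This bounds $Y$.
\end{proof}

\subsection{Compactness}
The Levi-Civita substitution $z=\zeta^2$, $dt=|\zeta|^2ds$ turns \eqref{eq:hill} into
\begin{gather}
\zeta''+2i|\zeta|^2\zeta'+\frac\Gamma4\zeta=\frac3{16}\big(\zeta^5+6\zeta^3\bar\zeta^2+5\zeta\bar\zeta^4\big),\label{eq:LC}\\
4|\zeta'|^2+\Gamma|\zeta|^2-3(\re\zeta^2)^2|\zeta|^2=2.\label{eq:LCenergy}
\end{gather}
The left side of \eqref{eq:LCenergy} is a first integral of \eqref{eq:LC}. A quarter arc lifts to a solution $\zeta=\zeta_1+i\zeta_2$ in the closed first quadrant $\mathcal Q$, with
\begin{equation}\label{eq:bc}
\zeta_2=\zeta_1'=0\ \text{ at the start},\qquad \zeta_1=\zeta_2,\ \ \zeta_1'+\zeta_2'=0\ \text{ at the end}.
\end{equation}
At a collision, that is, at a zero of $\zeta$, we have $|\zeta'|^2=1/2$.

\begin{proposition}\label{prop:proper}
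The function $\Gamma\colon\G\to\R$ is proper.
\end{proposition}

\begin{proof}
Take a sequence of quarter arcs along which $\Gamma$ converges, and parametrize the lifts on intervals $[-S_k,0]$. By Lemma \ref{lem:bounded} and \eqref{eq:LCenergy}, both $\zeta$ and $\zeta'$ are bounded. After passing to a subsequence we have $S_k\to S\in[0,\infty]$, and the lifts converge on compact sets to a bounded solution in $\mathcal Q$. It satisfies the end condition in \eqref{eq:bc}, and also the start condition if $S<\infty$.

We have $S>0$, since the two conditions at the same point would force $\zeta=\zeta'=0$. There is no collision in $(-S,0)$, because a solution that passes through $0$ leaves $\mathcal Q$. There is no collision at $s=0$ either, because $\zeta_1'=-\zeta_2'\ne0$ would put the solution outside $\mathcal Q$ just before. Hence $y>0$ at the end, and $w$ decreases from a positive, possibly infinite, value to $0$ on $(-S,0]$.

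Suppose that $S=\infty$. The $\alpha$-limit set is compact, invariant and lies over $\mathcal Q$, so it contains no collision. The monotone function $w$ is constant on it. By \eqref{eq:mono} we have $y\equiv0$ there, and then $\dot x\equiv0$ by \eqref{eq:hill}. Since $w\ge0$, the limit set is the equilibrium $x_1=3^{-1/3}$. As $2x_1^3=2/3$, this contradicts Lemma \ref{lem:inner}.

Suppose next that $\zeta(-S)=0$, and put $\tau=s+S$. Then $\zeta_1=O(\tau^2)$, and the real part of \eqref{eq:LC} gives $\zeta_1''=O(\tau^2)$. Therefore $\dot y=2(\zeta_1\zeta_2)'/|\zeta|^2=O(\tau^2)$. Thus $w\to0$ as $\tau\to0$, which is again a contradiction.

The limit is therefore a weak quarter arc. By Lemma \ref{lem:tangent} it lies in $\G$.
\end{proof}

By Lemma \ref{lem:tangent}, a quarter arc is determined by the pair $(x_0,\Gamma)$, where $x_0=x(0)$. For $x_0>0$ and $3x_0^2+2/x_0>\Gamma$, consider the solution that starts perpendicularly at $x_0$ with $\dot y(0)>0$. Let $\Omega$ be the set of pairs $(x_0,\Gamma)$ for which this solution reaches $w=0$ at some time $T$, without collision and with $y>0$ on $(0,T]$. Since $\dot w(T)<0$, the set $\Omega$ is open, and the functions $T$ and
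\[
X(x_0,\Gamma):=x(T)
\]
are real analytic on it. We have $\G=X^{-1}(0)$.

\begin{proposition}\label{prop:kepler}
There is $\Gamma_1>0$ such that for $\Gamma\ge\Gamma_1$ the function $X(\cdot,\Gamma)$ has exactly one zero. This zero is simple and depends continuously on $\Gamma$. After rescaling, the arc tends to a quarter of a circular Kepler orbit as $\Gamma\to\infty$.
\end{proposition}

\begin{proof}
Consider quarter arcs with $\Gamma\to\infty$. Since $x_0<2$ and $3x_0^2+2/x_0>\Gamma$, the product $\Gamma x_0$ is bounded. By \eqref{eq:LC} and \eqref{eq:LCenergy}, a subsequence of the functions $\Gamma^{1/2}\zeta$, in the time $\varphi=\Gamma^{1/2}s/2$, converges on compact sets to
\[
a_1\cos\varphi+ia_2\sin\varphi,\qquad a_1,a_2\ge0,\quad a_1^2+a_2^2=2 .
\]
This curve leaves $\mathcal Q$ before $\varphi=4$, so the end times are bounded. In the limit the end condition reads $a_1\cos\varphi=a_2\sin\varphi$ and $a_1\sin\varphi=a_2\cos\varphi$. It forces $a_1=a_2=1$. Hence $\Gamma x_0\to1$.

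The curve $\Gamma z$, in the time $\Gamma^{3/2}t$, solves an $O(\Gamma^{-3/2})$ perturbation of the Kepler problem with semi-major axis $1$. In that problem an orbit starting at an apsis $\xi>0$ first has $\dot y=0$ at the end of its minor axis, where $x=\xi-1$. Thus $\Gamma X(\xi/\Gamma,\Gamma)$ is defined for $\xi$ near $1$ and converges to $\xi-1$ in $C^1$. The proposition follows.
\end{proof}

\subsection{Ovals}
Put $h=r^2\dot\theta=M-r^2$. Every quarter arc has $\dot r(0)=\dot r(T)=0$ and $h(T)=-y(T)\dot x(T)$. In particular an oval has $\dot x(T)\le0$.

\begin{proposition}\label{prop:oval}
The ovals form an open and closed subset of $\G\cap\{\dot x(T)\le0\}$. Every oval has $\Gamma>0$, and every quarter arc with sufficiently large $\Gamma$ is an oval.
\end{proposition}

\begin{proof}
The radial equation is $\ddot r=M^2r^{-3}-r^{-2}+r(3\cos^2\theta-1)$. Differentiating it and using \eqref{eq:mono}, we get
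\begin{equation}\label{eq:radial}
\dddot r+q\,\dot r=-f,\qquad \dot h=-3xy-2r\dot r,
\end{equation}
where
\[
f=3\sin2\theta\,\Big(\frac Mr+r\dot\theta\Big),\qquad q=\frac{3M^2}{r^4}-\frac2{r^3}+1-3\cos^2\theta .
\]

Consider a quarter arc with $\dot r\ge0$ and $\dot\theta\ge0$. Then $xy\ge0$, so the analytic function $h$ is strictly decreasing. Hence $h>0$ on $[0,T)$ and $f>0$ on $(0,T)$. If $\dot r$ had a double zero at some $t_0\in[0,T]$, variation of constants in \eqref{eq:radial} would give $\dot r<0$ on a punctured neighborhood of $t_0$ in $[0,T]$. So there is no double zero. The arc is an oval, and $\ddot r(0)>0>\ddot r(T)$. This proves closedness.

These strict inequalities also show that $\dot r>0$ on $(0,T)$ for all quarter arcs near an oval. Moreover, $\dot h(T)=0$ for every quarter arc, and at an oval
\[
\ddot h(T)=-y(T)\big(3\dot x(T)+2\ddot r(T)\big)>0 .
\]
Thus nearby arcs have $h>h(T)$ on a left neighborhood of $T$ of uniform size, and $h>0$ on the rest of $[0,T)$. If $\dot x(T)\le0$, then $h(T)\ge0$ and the arc is an oval. This proves openness.

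For an oval put $Y=y(T)$ and $V=-\dot x(T)\ge0$. We integrate $\frac d{dt}(\dot x-2y)=3x-x/r^3$ and use $h\ge YV$. If $V>0$, this gives
\[
V<\int_0^T\frac x{r^3}\,dt=\int_0^{\pi/2}\frac{\cos\theta}{h}\,d\theta\le\frac1{YV}.
\]
In every case $V^2<1/Y$, and so $\Gamma=2/Y-V^2>0$.

For large $\Gamma$, Proposition \ref{prop:kepler} gives $\dot\theta>0$, and $qT^2$ is uniformly close to $\pi^2/4$. The operator $-d^2/dt^2-q$ with Dirichlet conditions on $[0,T]$ then has a positive Green's function. Hence $\dot r>0$ on $(0,T)$ by \eqref{eq:radial}.
\end{proof}

\subsection{The Fourier equation}\label{sec:fourier}
We look for solutions of \eqref{eq:LC} of the form
\[
\zeta=\sqrt{\eps\omega}\,Z(\varphi),\qquad Z=e^{i\varphi}U(\varphi),\qquad \varphi=\omega s,
\]
where $U$ is $\pi$-periodic with mean $\langle U\rangle=1$. For odd $n$ put $e_n=e^{i(n-1)\varphi}$, and let $N=1-i\,d/d\varphi$ and $\sigma=e^{4i\varphi}$. Then $Ne_n=ne_n$, $\sigma e_n=e_{n+4}$ and $\bar e_n=e_{2-n}$. Let $V^+$ and $V^-$ be the spaces of series $\sum v_ne_n$ with real coefficients, supported on $n\equiv1$ and $n\equiv3 \pmod 4$ respectively. If $U\in V^+\oplus V^-$, the orbit is $\rho_1$-symmetric. If $U\in V^+$, it is doubly symmetric.

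With $\eta=3\eps^2/16$ and $\beta=\Gamma/(4\omega^2)$, equation \eqref{eq:LC} becomes $N^2U+P(U)-\beta U=0$, where
\[
P(U)=2\eps|U|^2NU+\eta\,Q(U),\qquad Q(U)=\sigma U^5+6U^3\bar U^2+5\bar\sigma U\bar U^4 .
\]
Taking the mean gives $\beta=\beta(U):=1+\langle P(U)\rangle$. We therefore have to solve
\begin{equation}\label{eq:G}
G(U):=N^2U+P(U)-\beta(U)U=0 .
\end{equation}
For a solution, the quantity
\[
K=4|NU|^2+4\beta|U|^2-3\eps^2(\re Z^2)^2|U|^2
\]
is constant, and \eqref{eq:LCenergy} reads $\eps\omega^3K=2$. Every solution with $K>0$ thus determines $\omega$, and an orbit of \eqref{eq:hill} with
\begin{equation}\label{eq:Gamma}
\Gamma^3=\frac{256\,\beta^3}{(\eps K)^2}.
\end{equation}

We use the norms $\|v\|=\sum|v_n|$ and $|v|_2=(\sum|v_n|^2)^{1/2}$, and the real inner product $(\cdot,\cdot)$ of $|\cdot|_2$. They satisfy $\|uv\|\le\|u\|\|v\|$ and $|uv|_2\le\|u\||v|_2$. From now on $0<\eps\le0.42$, so that $\eta\le0.07875\,\eps\le0.033075$.

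The derivative of $P$ is $P'(U)v=2\eps|U|^2Nv+Av+B\bar v$, with
\begin{equation}\label{eq:AB}
\begin{aligned}
A&=2\eps\bar U\,NU+\eta\,(5\sigma U^4+18|U|^4+5\bar\sigma\bar U^4),\\
B&=2\eps U\,NU+\eta\,(12U^3\bar U+20\bar\sigma U\bar U^3).
\end{aligned}
\end{equation}
At $U=1$ we have $\beta(1)=1+2\eps+6\eta$ and $N^2+P'(1)-\beta(1)=\Lambda+C$, where
\begin{gather*}
\Lambda e_n=\Lambda_ne_n,\qquad \Lambda_n=n^2-1+2\eps n+12\eta,\\
Cv=(2\eps+12\eta)\bar v+5\eta(\sigma+\bar\sigma)v+20\eta\bar\sigma\bar v .
\end{gather*}
In both norms $C$ is bounded by $2\eps+42\eta\le2.23$.

Suppose that $U\in V^+$ satisfies
\begin{equation}\label{eq:region}
\langle U\rangle=1,\qquad \|U-1\|\le0.03,\qquad \|NU-1\|\le0.09 .
\end{equation}
The coefficients of the quartic terms in \eqref{eq:AB} add up to $60$. Since $1.03^2-1=0.0609$, $1.03\cdot1.09-1=0.1227$ and $1.03^4-1<0.1256$, we obtain
\begin{equation}\label{eq:est1}
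\|(P'(U)-P'(1))v\|\le\eps\,(0.122\|Nv\|+1.09\|v\|),
\end{equation}
and the same estimate for $|\cdot|_2$. If $\langle v\rangle=0$, then $|\langle P'(1)v\rangle|\le25\eta\|v\|$. For such $v$ it follows that
\begin{equation}\label{eq:est2}
|\beta'(U)v|\le\eps\,(0.122\|Nv\|+3.06\|v\|),\qquad\text{and so}\qquad |\beta(U)-\beta(1)|\le0.103\,\eps .
\end{equation}

Our approximate solution is
\[
U_0=1-b\bar\sigma,\qquad b=\frac{5\eta}{d},\qquad d=\Lambda_{-3}=8-6\eps+12\eta .
\]
Here $5.8769\le d\le8$, and $b$ is increasing in $\eps$ with $b\le0.02814$.

\begin{proposition}\label{prop:exist}
For $0<\eps\le0.42$, equation \eqref{eq:G} has a solution $U_\eps=U_0+u\in V^+$, analytic in $\eps$, with
\[
\langle u\rangle=0,\qquad \|Nu\|\le0.005,\qquad \|u\|\le0.0012 .
\]
It satisfies \eqref{eq:region}, and $G'(U_\eps)$ is injective on the elements of $V^+$ with mean zero.
\end{proposition}

\begin{proof}
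Expansion gives
\begin{align*}
|U_0|^2NU_0&=1-2b^2-b\sigma+(2b+3b^3)\bar\sigma-3b^2\bar\sigma^2,\\
Q(U_0)&=(6-25b+36b^2-30b^3+18b^4)+(5-18b+30b^2-36b^3-6b^5)\bar\sigma\\
&\quad+(1-12b+30b^2-18b^3+20b^4)\sigma+(-5b+18b^2-10b^3+12b^4)\bar\sigma^2\\
&\quad+(6b^2-20b^3-5b^5)\sigma^2+(5b^4-6b^3)\bar\sigma^3+5b^4\sigma^3-b^5\bar\sigma^4 .
\end{align*}
In particular
\begin{equation}\label{eq:beta0}
\beta(U_0)=1+2\eps-4\eps b^2+\eta\,(6-25b+36b^2-30b^3+18b^4).
\end{equation}
By the choice of $b$, the residual $R=G(U_0)$ has the coefficients
\begin{align*}
R_{-3}&=2\eps b^3+\eta\,(5b^2-30b^4+12b^5),&|R_{-3}|&\le0.00016,\\
R_5&=\eta\,(1-10\eps/d-12b+30b^2-18b^3+20b^4),&|R_5|&\le0.008,\\
R_{-7}&=-6\eps b^2+\eta\,(-5b+18b^2-10b^3+12b^4),&|R_{-7}|&\le0.0067 .
\end{align*}
The remaining coefficients have total size at most $0.00017$. For the bound on $R_5$, use $1/d\ge(1+0.63\eps)/8$ and $b\ge5\eta/8$ to get
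\[
-0.06\le R_5/\eta\le1-\tfrac54\eps-2\eps^2,
\]
and note that $\frac3{16}\eps^2(1-\frac54\eps-2\eps^2)\le0.0076$.

The ratio $|n|/\Lambda_n$ is at most $0.511$ for $n=-3$, at most $0.21$ for $n=5$, and at most $1/6$ for all other $n\equiv1\pmod4$ with $n\ne1$. Also $\Lambda_5\ge24$, and $\Lambda_n\ge42$ for these other $n$. Therefore
\[
\|N\Lambda^{-1}R\|\le0.003,\qquad \|\Lambda^{-1}R\|\le0.00053 .
\]

Consider the map $\mathcal T(u)=u-\Lambda^{-1}G(U_0+u)$ on the ball $\|Nu\|\le0.005$ in the mean zero part of $V^+$. On this space $\|v\|\le\|Nv\|/3$, so $U=U_0+u$ satisfies \eqref{eq:region}. Let $\Pi$ be the projection that removes the mean. Then $G'(U)v=\Lambda v+\Pi Cv+Ev$, where
\[
Ev=\Pi(P'(U)-P'(1))v-(\beta(U)-\beta(1))v-(\beta'(U)v)(U-1).
\]
By \eqref{eq:est1} and \eqref{eq:est2} we have $\|Ev\|\le0.56\,\eps\|Nv\|$, and hence $\|N\Lambda^{-1}Ev\|\le0.121\|Nv\|$.

For $|n|\ge5$ we have $\|N\Lambda^{-1}\Pi Ce_n\|\le0.511\cdot2.23\le0.228|n|$. The vector $Ce_{-3}$ has no $e_{-3}$ component, so for $n=-3$ the corresponding bound is $0.21\cdot2.23\le0.228|n|$. Thus $\mathcal T$ has Lipschitz constant at most $0.35$ for the norm $\|N\cdot\|$.

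Since $0.003+0.35\cdot0.005<0.005$, the map $\mathcal T$ sends the ball into its interior. Its fixed point satisfies
\[
\|u\|\le0.00053+0.35\cdot0.005/3\le0.0012 .
\]
The Lipschitz bound gives the injectivity of $G'(U_\eps)$, and the implicit function theorem gives analyticity.
\end{proof}

By \eqref{eq:est2} we also have
\begin{equation}\label{eq:dbeta}
|\beta(U_\eps)-\beta(U_0)|\le0.0043\,\eps .
\end{equation}

\begin{lemma}\label{lem:energy}
The function $U_\eps$ defines a quarter arc $g_\eps$. Its Jacobi constant tends to $\infty$ as $\eps\to0$, is larger than $4.36$ for all $\eps\le0.42$, and is smaller than $4.65$ for $0.36\le\eps\le0.42$.
\end{lemma}

\begin{proof}
Averaging $K$, we write $K/4=1+\beta+\kappa$ with
\[
\kappa=|NU-1|_2^2+\beta\,|U-1|_2^2-2\eta\,\big\langle|U|^6+\re\sigma U^5\bar U\big\rangle .
\]
By \eqref{eq:region}, the first two terms add up to a number in $[0,0.01]$. The last mean differs from $1-5b$ by at most $5\|u\|+2(1.03^6-1.18)\le0.035$. Together with \eqref{eq:beta0} and \eqref{eq:dbeta}, this gives
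\begin{align*}
\beta&\ge1+1.98\eps+0.99\eps^2,&-0.1\le\kappa&\le0.01-0.3\eps^2&&(\eps\le0.42),\\
\beta&\le1+2.01\eps+1.04\eps^2,&\kappa&\ge-0.36\eps^2&&(0.36\le\eps\le0.42).
\end{align*}
In the second line we used $b\ge0.0198$.

In particular $K>0$, so $U_\eps$ defines an orbit. By \eqref{eq:region} we have $(\arg Z)'=\re(NU/U)>0$. Since $U_\eps\in V^+$, the interval $0\le\varphi\le\pi/4$ gives a quarter arc.

By \eqref{eq:Gamma} we have $\Gamma^3=16\beta^3\eps^{-2}(1+\beta+\kappa)^{-2}$, which increases with $\beta$ and decreases with $\kappa$. On the respective ranges of $\eps$ we get
\[
\frac{16(1+1.98\eps+0.99\eps^2)^3}{\eps^2(2.01+1.98\eps+0.69\eps^2)^2}\le\Gamma^3,\qquad
\Gamma^3\le\frac{16(1+2.01\eps+1.04\eps^2)^3}{\eps^2(2+2.01\eps+0.68\eps^2)^2}.
\]
In each bound the numerator divided by $\eps^2$ is decreasing, so both bounds are decreasing. The lower bound exceeds $83.4>4.36^3$ at $\eps=0.42$. The upper bound is less than $100.3<4.65^3$ at $\eps=0.36$.
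\end{proof}

\subsection{The second variation}
Let $L=N^2+P'(U_\eps)-\beta(U_\eps)$. With $\beta$ and $K$ frozen, $Z=e^{i\varphi}U_\eps$ is a critical point of the action
\begin{gather*}
\mathcal A(Z)=\Big\langle\tfrac12|Z'|^2+\tfrac\eps2|Z|^2\im(\bar ZZ')+W(Z)\Big\rangle,\\
W=\tfrac K8-\tfrac\beta2|Z|^2+\tfrac38\eps^2(\re Z^2)^2|Z|^2,
\end{gather*}
and $|Z'|^2=2W$ along it. The Hessian in the direction $e^{i\varphi}v$ is $(Lv,v)$. Thus $L$ is symmetric. It preserves the four mutually orthogonal spaces $V^\pm$ and $iV^\pm$. Set
\[
\Psi(\eps)=\min\{(Lv,v)\mid v\in V^-,\ v_{-1}=1\}.
\]
The minimum exists by the first part of the next lemma.

\begin{lemma}\label{lem:signs}
For $0<\eps\le0.42$ the following hold.
\begin{enumerate}
\item If $v_{\pm1}=0$, then $(Lv,v)\ge2.8|v|_2^2$. If also $v_{\pm3}=0$, then $(Lv,v)\ge16|v|_2^2$.
\item The operator $L$ is positive definite on $V^+$, and $(Lv,v)<0$ for $v=ie_{-1}$.
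\item We have $\Psi(\eps)<0$ for $\eps\le0.36$, and $\Psi(0.42)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=\Lambda+C+\Delta$. By \eqref{eq:est1} and \eqref{eq:est2},
\[
|\Delta v|_2\le\eps\,(0.122|Nv|_2+1.193|v|_2).
\]
Hence $(Lv,v)\ge\sum(\Lambda_n-0.026n^2-2.76)|v_n|^2$, which gives (1).

Next, $(Le_1,e_1)\ge4\eps+24\eta-1.32\eps\ge2.6\eps$. The part of $Le_1$ orthogonal to $e_1$ has norm at most $30\eta+1.32\eps\le3.7\eps$. Since $(3.7\eps)^2/2.8<2.6\eps$, part (1) shows that $L$ is positive definite on $V^+$. For $v=ie_{-1}$ we have $(Lv,v)\le-2\eps-8\eta+1.32\eps<0$. This proves (2).

For (3), let $L_0$ be obtained from $L$ by replacing $U_\eps$ with $U_0$ and dropping all terms of degree at least three in $b$. We estimate $L-L_0$.
\begin{itemize}
\item The term $2\eps|U|^2Nv$ changes by at most $4\eps\cdot1.03\cdot0.0012\,|Nv|_2$.
\item By \eqref{eq:AB}, the multipliers $A$ and $B$ together change by at most
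\[
4\eps(1.09\cdot0.0012+1.03\cdot0.005)+240\eta\cdot1.03^3\cdot0.0012\le0.051\eps .
\]
\item The change of $\beta$ is bounded by \eqref{eq:dbeta}, and the dropped terms contribute at most $273\eta b^3\le0.0005\eps$.
\end{itemize}
Altogether
\begin{equation}\label{eq:L0}
|(L-L_0)e_n|_2\le\eps\,(0.005|n|+0.06).
\end{equation}

In $L_0$ we have $|U_0|^2=1+b^2-b(\sigma+\bar\sigma)$, and the multipliers are
\begin{align*}
A_0&=2\eps(1-3b^2-b\sigma+3b\bar\sigma)+\eta\big[18-40b+72b^2\\
&\qquad+(5-36b+30b^2)(\sigma+\bar\sigma)+18b^2(\sigma^2+\bar\sigma^2)\big],\\
B_0&=2\eps(1+2b\bar\sigma-3b^2\bar\sigma^2)+\eta\big[12-60b+36b^2+(20-36b+60b^2)\bar\sigma\\
&\qquad+(60b^2-12b)\sigma+(36b^2-20b)\bar\sigma^2\big].
\end{align*}
Using \eqref{eq:beta0}, we read off $L_0e_{-1}=l_{11}e_{-1}+l_{12}e_3+v^*$ and $(L_0e_3,e_3)=l_{22}$, where
\begin{align*}
l_{11}&=-2\eps(1-2b+2b^2)+\eta\,(32-51b+96b^2),\\
l_{12}&=2\eps+\eta\,(17-96b+66b^2),\\
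l_{22}&=8+6\eps+4\eps b^2+\eta\,(12-27b+96b^2),\\
v^*&=\big[2\eps(4b-3b^2)+\eta(5-56b+66b^2)\big]e_{-5}+\eta(78b^2-12b)e_7+18\eta b^2e_{-9}.
\end{align*}

\emph{The range $\eps\le0.36$.} Here $b\le0.153\eps^2\le0.02$. Hence
\[
l_{11}/\eps\le-2+6\eps+b(4-9.2\eps)\le-1.98+6\eps,\qquad l_{12}\ge2\eps+2.8\eps^2,\qquad l_{22}\le10.5 .
\]
Take $v=e_{-1}-0.3\eps\,e_3$. The error \eqref{eq:L0} contributes at most $0.081\eps$ to $(Lv,v)$. Therefore
\[
(Lv,v)/\eps\le-1.98+5.745\eps-1.68\eps^2+0.081 .
\]
The right side is increasing on this range and is less than $-0.04$ at $\eps=0.36$.

\emph{The value $\eps=0.42$.} Now $\eta=0.033075$ and $b=0.028139\ldots$, which gives
\[
l_{11}>0.2193,\qquad 1.314<l_{12}<1.315,\qquad l_{22}>10.895,\qquad |v^*|_2<0.21 .
\]
By \eqref{eq:L0},
\[
(Le_{-1},e_{-1})\ge0.192,\qquad |(Le_{-1},e_3)|\le1.343,\qquad (Le_3,e_3)\ge10.86 .
\]
The part of $Le_{-1}$ orthogonal to $e_{-1}$ and $e_3$ has norm at most $0.24$. The corresponding part of $Le_3$ has norm at most $25\eta+|\Delta e_3|_2\le1.5$. By (1), minimizing over the modes with $|n|\ge5$ lowers the quadratic form by at most
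\[
\tfrac1{16}\big(0.24|v_{-1}|+1.5|v_3|\big)^2\le0.0072\,v_{-1}^2+0.282\,v_3^2 .
\]
Finally,
\[
(0.192-0.0072)(10.86-0.282)>1.95>1.81>1.343^2 .
\]
Hence $L$ is positive definite on $V^-$, and $\Psi(0.42)>0$.
\end{proof}

\begin{proposition}\label{prop:stab}
The orbit $g_\eps$ is linearly stable if $\Psi(\eps)<0$, and hyperbolic if $\Psi(\eps)>0$.
\end{proposition}

\begin{proof}
We use the identity
\[
\tfrac12|Z'|^2+W=|Z'|\sqrt{2W}+\tfrac12\big(|Z'|-\sqrt{2W}\big)^2 .
\]
It writes $\mathcal A$ as the Jacobi--Maupertuis functional, which is independent of the parametrization, plus a square that vanishes along the orbit. Decompose a variation as $e^{i\varphi}v=\alpha Z'+\nu\,iZ'/|Z'|$ with real $\alpha$ and $\nu$. Then
\begin{equation}\label{eq:split}
(Lv,v)=\big\langle\nu'^2-\Theta\nu^2\big\rangle+\big\langle(|Z'|\alpha'+\chi\nu)^2\big\rangle,
\end{equation}
where $\Theta$ and $\chi$ are smooth and $\pi/2$-periodic. The equation $\nu''+\Theta\nu=0$ is the normal variational equation at fixed energy. The orbit has period $\pi$ in $\varphi$. So its linearized return map is conjugate to the square of the monodromy $\Phi$ of this equation over $[0,\pi/2]$.

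The operator $-d^2/d\varphi^2-\Theta$ has $\pi/2$-periodic eigenvalues $\lambda_j$ and $\pi/2$-antiperiodic eigenvalues $\lambda_j'$. By the oscillation theorem \cite[Theorem 2.1]{MW} they satisfy
\[
\lambda_0<\lambda_1'\le\lambda_2'<\lambda_1\le\cdots .
\]
Moreover, $|\operatorname{tr}\Phi|>2$ if $\lambda_1'<0<\lambda_2'$, and $|\operatorname{tr}\Phi|<2$ if $\lambda_2'<0<\lambda_1$.

The space $V^-\oplus iV^-$ corresponds to antiperiodic $\alpha$ and $\nu$, and on such functions $\alpha\mapsto\alpha'$ is invertible. By \eqref{eq:split}, the index and nullity of $L$ on this space equal those of the antiperiodic problem. By Lemma \ref{lem:signs}, $L$ has index one and nullity zero on $iV^-$. On $V^-$ it has index one and nullity zero if $\Psi<0$, and it is positive definite if $\Psi>0$. Thus $\lambda_2'<0$ in the first case, and $\lambda_1'<0<\lambda_2'$ in the second.

It remains to show that $\lambda_1>0$. Let $\nu\neq0$ be periodic with $\langle\chi\nu/|Z'|\rangle=0$. Then some periodic $\alpha$ makes the second term in \eqref{eq:split} vanish. Adding a constant to $\alpha$ adds a multiple of $iNU_\eps$ to $v$, so we can arrange that $\im v_1=0$. By parts (1) and (2) of Lemma \ref{lem:signs}, $(Lv,v)>0$. The periodic form is therefore positive on a subspace of codimension at most one, and $\lambda_1>0$.
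\end{proof}

\section{Proofs of Theorems \ref{thm:global} and \ref{thm:break} and of Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:global}]
The assertions preceding (1) follow from Propositions \ref{prop:proper}, \ref{prop:kepler} and \ref{prop:oval}, after enlarging $\Gamma_1$. The set $\G$ is the zero set of a real analytic function on $\Omega$, so it is locally path connected \cite{Loj}. Hence $g$ is path connected, and it is open and closed in $\G$.

Suppose that $\Gamma$ is bounded below on $g$. By properness, $g\cap\{\Gamma\le\Gamma_1\}$ is compact. It therefore has a relatively compact open neighborhood $O$ in $\Omega\cap\{\Gamma\le\Gamma_1\}$ whose boundary contains no zero of $X$. By homotopy invariance of the Brouwer degree, the degree of $X(\cdot,\Gamma)$ on the slice $O_\Gamma$ does not depend on $\Gamma\le\Gamma_1$. It equals $\pm1$ at $\Gamma_1$ by Proposition \ref{prop:kepler}. It equals $0$ for very negative $\Gamma$, where the slice is empty. This contradiction shows that the interval $\Gamma(g)$ is all of $\R$, and proves (1).

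For (2), let $s_1$ be the supremum of those $s$ for which $\gamma([0,s])$ consists of ovals. We apply Proposition \ref{prop:oval}. By closedness, $\gamma(s_1)$ is an oval. Since ovals have $\Gamma>0$, we get $s_1<1$. There are parameters $s>s_1$ arbitrarily close to $s_1$ for which $\gamma(s)$ is not an oval. By openness these arcs have $\dot x(T)>0$, so they are looped. By continuity $\dot x(T)=0$ at $s_1$, so $\gamma(s_1)$ is cusped. As $\gamma(0)$ is nearly circular, $s_1>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:break}]
Let $g_\eps$ be the family from Lemma \ref{lem:energy}. It is continuous in $\G$, and its Jacobi constant exceeds $\Gamma_1$ for small $\eps$. So it lies in $g$.

We regard $G$ as a real analytic map on the functions $U\in V^+\oplus V^-$ with $\langle U\rangle=1$ and $\|N^2U\|<\infty$. Its values have mean zero and finite norm $\|\cdot\|$. The map $G$ commutes with the shift $\varphi\mapsto\varphi+\pi/2$, which acts as $\pm1$ on $V^\pm$. Its derivative at $U_\eps$ is a compact perturbation of $N^2$ and preserves the splitting.

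On the mean zero part of $V^+$ this derivative is injective by Proposition \ref{prop:exist}, and hence invertible. On $V^-$ it equals $L$. The compression of $L$ to $\{v_{-1}=0\}$ is invertible by Lemma \ref{lem:signs}(1). Let $p$ denote the coefficient of $e_{-1}$ in $U$. By the implicit function theorem, all components of $G(U)=0$ except the one along $e_{-1}$ have a locally unique analytic solution $U(\eps,p)$ for small $p$, with $U(\eps,0)=U_\eps$.

The shift sends $U(\eps,p)$ to $U(\eps,-p)$. The remaining equation is therefore odd in $p$, and has the form
\[
p\,\widehat\Psi(\eps,p^2)=0
\]
with $\widehat\Psi$ analytic. The vector $v=\partial_pU(\eps,0)\in V^-$ satisfies $v_{-1}=1$ and $Lv=\widehat\Psi(\eps,0)e_{-1}$. It is thus the minimizer in the definition of $\Psi$, and $\widehat\Psi(\eps,0)=\Psi(\eps)$. In particular $\Psi$ is analytic.

By Lemma \ref{lem:signs}(3), there is $\eps_*\in(0.36,0.42)$ at which $\Psi$ changes sign from negative to positive. Lemma \ref{lem:energy} gives the bounds on $\Gamma$, and Proposition \ref{prop:stab} gives assertion (1).

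The zero $\eps_*$ has odd order. By the Weierstrass preparation theorem, near $(\eps_*,0)$ the function $\widehat\Psi(\eps,s)$ is a unit times a monic real polynomial of odd degree in $\eps$. For small $s\ge0$ let $\eps(s)$ be its smallest real root. By Puiseux's theorem, $\eps(s)$ is continuous on some interval $[0,s_0)$, and $\eps(0)=\eps_*$. The functions $U(\eps(p^2),p)$ solve \eqref{eq:G} and have $K>0$ for small $p$. They define a continuous family $g'_p$ of $\rho_1$-symmetric periodic orbits. These orbits are simple, because they are $C^1$-close to $g_{\eps_*}$, along which $\dot\theta>0$.

The involution $\rho_2$ exchanges the two half-axes of the $x$-axis. It acts by $U(\varphi)\mapsto\bar U(\pi/2-\varphi)=U(\varphi-\pi/2)$. Thus it maps $g'_p$ to $g'_{-p}$. The orbit $g'_p$ meets the positive $x$-axis only once, and this crossing determines its normalized function $U$. So $g'_p$ is $\rho_2$-symmetric only if $U$ is invariant under the shift, that is, only if $p=0$. This proves (2).
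\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Center the restricted problem at the light primary and rescale lengths by $\mu^{1/3}$, where $\mu$ is the mass ratio. As $\mu\to0$, the normalized Hamiltonian converges to $F$ in $C^\infty_{\rm loc}$ away from $q=0$, see \cite[Section 5.8]{FvK}. The two collinear equilibria next to this primary converge to those of $F$. Hence the normalized first critical value converges to $-3^{4/3}/2$.

The orbit $g_{0.42}$ is hyperbolic and has energy below this value. By the implicit function theorem it has a unique continuation at the same energy for small $\mu$. The continuation is hyperbolic, and it is a simple direct curve around the primary. It is $\rho_1$-symmetric by uniqueness, since the restricted problem is invariant under $\rho_1$.
\end{proof}

\end{document}
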